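\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand\R{\mathbf R}
\newcommand\Z{\mathbf Z}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}

\newtheorem*{introtheorem}{Comparison Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Isoparametric hypersurfaces and maximal diameter]{Isoparametric hypersurfaces and the maximal diameter theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The focal submanifolds of an isoparametric hypersurface with $g$ principal curvatures in $S^n$ lie at distance $\pi/g$, and the sphere is the union of two disk bundles over them. We prove that isoparametric families are exactly the extremal decompositions of this kind. Let a closed $n$-manifold with sectional curvature at least $1$ be, as a differentiable manifold, the union of disk bundles over submanifolds $A$ and $B$ of codimensions $m_1+1, m_2+1\geq 2$, and put $g=2(n-1)/(m_1+m_2)$. Then $d(A,B)\leq\pi/g$. Equality holds if and only if the curvature is identically $1$ and $A$, $B$ are the focal submanifolds of an isoparametric family. On a sphere it suffices to bound the $m$-th intermediate Ricci curvature, where $m=\max(m_1,m_2)$, so that the case $g=1$ is that of the theorems of Myers and Cheng. As a consequence, each isoparametric hypersurface has the widest embedded collar in its isotopy class, and only isoparametric hypersurfaces attain this width.
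\end{abstract}

\maketitle

\section{Introduction}

A hypersurface of the unit sphere $S^n$ whose principal curvatures are constant is called \textit{isoparametric}. Cartan began the study of these hypersurfaces and classified those with $g\leq 3$ distinct principal curvatures (see \cite{CR} for this and the history that follows). M\"unzner \cite{Mu} showed that the multiplicities alternate between two values $m_1,m_2$, which are equal if $g$ is odd, so that
\begin{equation}\label{eq:g}
n-1=g\,\frac{m_1+m_2}{2}.
\end{equation}
He also showed that the parallel family has two focal submanifolds, of codimensions $m_1+1$ and $m_2+1$ and at distance $\pi/g$, and that $S^n$ is the union of two disk bundles over them. From this decomposition he deduced that $g\in\{1,2,3,4,6\}$.

For $g=4$, Ferus, Karcher and M\"unzner \cite{FKM}, extending work of Ozeki and Takeuchi, obtained infinitely many inhomogeneous families from Clifford algebras. Stolz \cite{St} determined the possible multiplicities. Cecil, Chi and Jensen \cite{CCJ} proved that the Clifford examples are the only ones when $m_2\geq 3m_1-1$, a bound improved to $2m_1-1$ in the published version, and Chi \cite{Chi} settled the remaining cases. For $g=6$ the classification is due to Dorfmeister and Neher \cite{DN} and Miyaoka \cite{Mi}; see also \cite{QT}.

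The disk bundle decomposition survives any diffeomorphism of the sphere and any change of metric. One may ask what singles out the isoparametric position among all these others. For $g=1$ the answer is classical. If $\Ric\geq n-1$, then two points are at distance at most $\pi$ by Myers' theorem, and equality forces the round metric by Cheng's theorem \cite{Ch}. For $g=2$ it is the spherical Gehring link problem. Answering questions of Gromov \cite{Gr2}, Ge \cite{Ge} proved that linked spheres in $S^n$ are at distance at most $\pi/2$, with equality only for dual great spheres, and he observed that the bound persists when the sectional curvature is at least $1$. Related sharp estimates are found in \cite{Zh} and \cite{HKKZ} for three-dimensional bands, and in \cite{GW} and \cite{CW} for the focal radius. Ge's proof uses the convexity of the complement of a ball of radius $\pi/2$, which is not available at smaller distances. For $g=3$, Petrunin \cite{Pe} has found a different extremal property of the focal submanifolds, concerning their normal curvature. In this paper we answer the question for all $g$ at once, without using the classification.

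Let $N$ be a closed connected $n$-manifold. We call two disjoint closed submanifolds $A$, $B$ a \textit{dual pair of type} $(m_1,m_2)$ if their codimensions are $m_1+1\geq 2$ and $m_2+1\geq 2$, and $N$ is the union of closed tubular neighborhoods of $A$ and $B$ which meet exactly in their common boundary. No metric enters this definition. The manifolds $A$ and $B$ are necessarily connected. We define a rational number $g$ by \eqref{eq:g}, and we call the pair \textit{admissible} if $g$ is an integer which is even unless $m_1=m_2$. Every dual pair in a homotopy sphere is admissible (Corollary~\ref{co:adm}).

We write $\Ric_\ell\geq\ell$ if $\sum_{i=1}^\ell\sec(v,e_i)\geq\ell$ for all orthonormal vectors $v,e_1,\dots,e_\ell$. This condition weakens as $\ell$ grows, from $\sec\geq1$ for $\ell=1$ to $\Ric\geq n-1$ for $\ell=n-1$. Our main result is the following (see Section~\ref{se:main}).

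\begin{introtheorem}
Let $(A,B)$ be a dual pair of type $(m_1,m_2)$ in a closed Riemannian $n$-manifold $N$, and let $g=2(n-1)/(m_1+m_2)$. Suppose that either
\begin{enumerate}
\item[(a)] $\sec\geq 1$, or
\item[(b)] the pair is admissible and $\Ric_m\geq m$, where $m=\max(m_1,m_2)$.
\end{enumerate}
Then
\[
d(A,B)\leq \pi/g .
\]
Equality holds if and only if $N$ has constant curvature $1$ and the preimages of $A$ and $B$ in $S^n$ are the focal submanifolds of an isoparametric family with $g$ principal curvatures.
\end{introtheorem}

Here $d(A,B)$ is the least distance from a point of $A$ to a point of $B$. Thus one inequality has every isoparametric family in a sphere, homogeneous or not, as a case of equality, and up to coverings it has no others. As far as we know, both the inequality and the rigidity are new for $g\geq3$ even in the round sphere. There is a version for hypersurfaces (Theorem~\ref{th:hyp}). It shows, for example, that a hypersurface isotopic to one of those of \cite{FKM} has normal injectivity radius at most $\pi/8$ in any metric with $\sec\geq1$, and that equality makes the metric round and the hypersurface isoparametric. For pairs which are not admissible we prove a better bound, which is attained in complex projective spaces. Its cases of equality remain open (Remark~\ref{re:k}).

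We now outline the paper. Say that a path has $j$ alternations if it visits $B,A,B,\dots$ in this order $j$ times. In Section~\ref{se:paths} we show that the space of paths from $A$ to a point has a homology class of degree $m_2+m_1+m_2+\cdots$ ($j$ terms) which cannot be carried by paths with fewer than $j$ alternations. The homology of this space was computed by Grove and Halperin \cite{GH}, and the method goes back to \cite{BS} and \cite{Mu}. What we add is the filtration by alternations. Each alternation costs length $d(A,B)$, while Morse theory shows that classes of small degree are carried by paths of length at most $\pi$. This gives the inequality (Section~\ref{se:morse}). The comparison of length with homological degree in a path space is an idea of Gromov \cite{Gr1}. For metrics invariant under a group of cohomogeneity one, a related count of indices underlies the Weyl group bounds of \cite{GWZ}.

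In the case of equality, the same argument produces geodesics of length $\pi$ which meet $A$ and $B$ alternately at intervals of $\pi/g$. We study these in Section~\ref{se:alt}, where we also state the main step, Proposition~\ref{pr:key}: every geodesic normal to $A$ is of this kind. In Section~\ref{se:frames} we show with moving frames that this property forces constant curvature and constant principal curvatures. Sections~\ref{se:main} and~\ref{se:hyp} contain the theorems. Proposition~\ref{pr:key} is proved in Section~\ref{se:est}. As in \cite{EH}, we apply the strong maximum principle to a sum of two length functions. Here, however, one of them is the length of a geodesic of positive index, and its lower bound comes from the alternations.

\section{Dual pairs and their path spaces}\label{se:paths}

Let $(A,B)$ be a dual pair of type $(m_1,m_2)$. For $i\in\Z$ and $j\geq0$ set
\[
(W_i,\mu_i)=\begin{cases}(A,m_1)& i \text{ even},\\ (B,m_2)& i\text{ odd},\end{cases}
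\qquad d_j=\mu_1+\dots+\mu_j .
\]
Thus $W_i$ has codimension $\mu_i+1$. Let $d_j'$ be the number obtained in place of $d_j$ when $A$ and $B$ are interchanged, so that $d_{j}=m_2+d'_{j-1}$ and $d'_j=m_1+d_{j-1}$. For an admissible pair,
\begin{equation}\label{eq:adm}
\mu_{i+g}=\mu_i,\qquad d_g=d'_g=n-1,\qquad d_{g-1}=n-1-m_1 .
\end{equation}

Fix $p\in N$. All paths $c:[0,1]\to N$ in this section end at $p$. Path spaces have the uniform topology, and homology has coefficients in $\Z_2$. Let $\beta(c)$ be the largest $j\geq0$ for which there are times $s_1\leq\dots\leq s_j$ with $c(s_i)\in W_i$. Define $\alpha(c)$ in the same way with $A$ and $B$ interchanged. These numbers are finite, they differ by at most $1$, and the sets $\{\beta\geq j\}$ and $\{\alpha\geq j\}$ are closed. For $-1\leq j\leq\infty$ put
\[
X_j=\{c: c(0)\notin B,\ \beta(c)\leq j\},\qquad Y_j=\{c: c(0)\notin A,\ \alpha(c)\leq j\}.
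\]
Since $N\setminus B$ deformation retracts to $A$, the space $P(A,p)$ of paths from $A$ to $p$ is included in $X_\infty$ by a homotopy equivalence.

\begin{lemma}\label{le:top}
If $0\leq j<\infty$, then $H_q(X_j)=0$ for $q>d_j$. Moreover, $H_q(X_\infty)\neq0$ if and only if $q$ is one of the numbers $d_j$.
\end{lemma}

\begin{proof}
Let $0\leq j\leq\infty$ and $T=\{c:\beta(c)\leq j\}$. Replacing a path by a final segment of itself does not increase $\beta$, so $T$ is empty or contractible. If $c(0)\in B$, then $\alpha(c)=\beta(c)-1$. Hence $T$ is the union of the open sets $X_j$ and $Y_{j-1}$, whose intersection is $\{c\in Y_{j-1}:c(0)\notin B\}$.

Identify $N\setminus A$ with the normal bundle of $B$. Let $Y'=\{c\in Y_{j-1}:c(0)\in B\}$, and let $\xi\to Y'$ be the pull-back of this bundle by $c\mapsto c(0)$. Prefixing to $c$ a path in $N\setminus A$ does not change $\alpha(c)$. We can therefore map $Y_{j-1}$ to $\xi$ by $c\mapsto(\sigma*c,c(0))$, where $\sigma$ is the radial segment from $B$ to $c(0)$. Prefixing the reversed segment gives a homotopy inverse, and the homotopies preserve the point of $N\setminus A$. Thus the pair $(Y_{j-1},X_j\cap Y_{j-1})$ is homotopy equivalent to $(\xi,\xi\setminus Y')$. For $q\geq1$, the exact sequence of $(T,X_j)$, excision and the Thom isomorphism give
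\[
H_q(X_j)\cong H_{q+1}(T,X_j)\cong H_{q+1}(Y_{j-1},X_j\cap Y_{j-1})\cong H_{q-m_2}(Y_{j-1}).
\]
In the same way $H_q(Y_j)\cong H_{q-m_1}(X_{j-1})$. Since $X_{-1}$ and $Y_{-1}$ are empty, the first assertion follows by induction on $j$. Since $X_\infty$ and $Y_\infty$ are not empty, the second follows by induction on $q$.
\end{proof}

\begin{corollary}[compare \cite{Mu}, \cite{GH}]\label{co:adm}
A dual pair in a homotopy sphere is admissible.
\end{corollary}

\begin{proof}
The inclusion of $N\setminus B$ in $N$ is null-homotopic, so $X_\infty$ is fiber homotopy equivalent to $(N\setminus B)\times\Omega N$. Hence $H_{n-1}(X_\infty)\neq0$, and $n-1=d_i$ for some $i$. Likewise $n-1=d'_j$ for some $j$. Since $d_{j-1}<d'_j<d_{j+1}$, we have $i=j$. Then $2(n-1)=j(m_1+m_2)$, and if $j$ is odd, the equation $d_j=d'_j$ gives $m_1=m_2$.
\end{proof}

\section{Consequences of Morse theory}\label{se:morse}

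From now on $N$ is Riemannian, and $w=d(A,B)$. We write $\nu^1A$ for the unit normal bundle of $A$, and $\gamma_v$ for the geodesic with initial velocity $v$. Let $\gamma=\gamma_v|_{[0,L]}$, with $v\in\nu^1A$. All vector fields along $\gamma$ are taken orthogonal to $\gamma'$. The \textit{index form}
\[
I(V,V)=\int_0^L\bigl(|V'|^2-\langle RV,V\rangle\bigr)\,dt-\langle S_vV(0),V(0)\rangle
\]
is defined on piecewise smooth fields with $V(0)$ tangent to $A$. Here $RV=R(V,\gamma')\gamma'$, and $S_v$ is the shape operator of $A$. The \textit{index} and \textit{nullity} of $\gamma$ are those of $I$ on the fields with $V(L)=0$. An \textit{$A$-Jacobi field} is the variation field of a family $\gamma_{v(s)}$ with $v(s)\in\nu^1A$. We denote by $\mathcal E$ the $(n-1)$-dimensional Euclidean space of parallel fields along $\gamma$.

\begin{lemma}\label{le:index}
If $\Ric_\ell\geq\ell$ and $L>\pi$, then $\gamma$ has index at least $n-\ell$.
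\end{lemma}

\begin{proof}
Evaluate $I$ on the fields $\sin(\pi t/L)E$, $E\in\mathcal E$. The resulting quadratic form on $\mathcal E$ has trace at most $\frac12\ell L(\pi^2/L^2-1)<0$ on every $\ell$-dimensional subspace. So at most $\ell-1$ of its $n-1$ eigenvalues are nonnegative.
\end{proof}

\begin{proposition}\label{pr:minimax}
Suppose that $\Ric_\ell\geq\ell$ and $d_j<n-\ell$. Then for every $p\in N$,
\begin{equation}\label{eq:minimax}
jw+d(p,W_j)\leq\pi .
\end{equation}
If equality holds, there is a geodesic of length $\pi$ from $A$ to $p$ with $\beta\geq j$.
\end{proposition}

\begin{proof}
By Lemma~\ref{le:top} there is a nonzero class in $H_{d_j}(P(A,p))$, and no cycle representing it lies in $X_{j-1}$. Every such cycle therefore contains a path with $\beta\geq j$. The length of this path is at least $jw+d(p,W_j)$.

Let $e(c)=\int_0^1|c'|^2$ be the energy. By Lemma~\ref{le:index}, all critical points with $e>\pi^2$ have index greater than $d_j$. So for $\epsilon>0$ the path space is obtained, up to homotopy, from a subset of $\{e\leq\pi^2+\epsilon\}$ by attaching cells of dimension greater than $d_j$. (Degenerate critical points are handled by approximation, which preserves the lower bound on the index; see \cite[\S\S16, 17, 22]{Mil}.) Hence our class is represented by a cycle in $\{e\leq\pi^2+\epsilon\}$. For $\epsilon\leq1$ we may take these cycles in a fixed finite dimensional manifold of broken geodesics, in which $\{e\leq\pi^2+1\}$ is compact.

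Let $\phi$ be the time one map of the negative gradient flow of $e$ on this manifold. The image of each cycle under $\phi$ represents the same class. So there are paths $c_\epsilon$ with $e(c_\epsilon)\leq\pi^2+\epsilon$ and $\beta(\phi c_\epsilon)\geq j$. A limit $c$ of such paths as $\epsilon\to0$ satisfies $\beta(\phi c)\geq j$ and
\[
\bigl(jw+d(p,W_j)\bigr)^2\leq e(\phi c)\leq e(c)\leq\pi^2 .
\]
This proves \eqref{eq:minimax}. In the case of equality $e(\phi c)=e(c)$, so $c=\phi c$ is a critical point, that is, a geodesic.
\end{proof}

\section{Alternating geodesics}\label{se:alt}

In this section, and in Sections~\ref{se:frames} and~\ref{se:est}, the pair is admissible and $w=\pi/g$. We set $t_i=iw$.

\begin{definition}
A unit speed geodesic $\gamma:[0,\pi]\to N$ is \textit{alternating} if $\gamma(t_i)\in W_i$ for $0\leq i\leq g$.
\end{definition}

Any path which visits $W_0,\dots,W_g$ in order has length at least $\pi$. Each piece $\gamma|_{[t_i,t_{i+1}]}$ of an alternating geodesic is a shortest segment between $A$ and $B$, so $\gamma$ is normal to $W_i$ at $t_i$. Let $\mathcal V$ be the space of fields along $\gamma$ with $V(\pi)=0$ and with $V(t_i)$ tangent to $W_i$ for $0\leq i<g$. Such a field comes from a variation through paths which visit $W_0,\dots,W_g$. Therefore
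\begin{equation}\label{eq:pos}
I\geq0\quad\text{on }\mathcal V .
\end{equation}

\begin{lemma}\label{le:lin}
Let $\gamma$ be alternating, and suppose that along $\gamma$ the trace of $R$ on every $m_1$-dimensional subspace of $\gamma'^\perp$ is at least $m_1$. Let $K=\{E\in\mathcal E:E(0)\perp A\}$. Then each $E\in K$ satisfies $RE=E$ on $[0,\pi]$, and $E(t_i)$ is tangent to $W_i$ for $0<i<g$. Furthermore, all eigenvalues of $R$ along $\gamma$ are at least $1$.
\end{lemma}

\begin{proof}
Let $K'$ consist of those $E\in\mathcal E$ for which $E(t_i)$ is tangent to $W_i$ for $0<i<g$. By \eqref{eq:adm}, $\dim K'\geq n-1-d_{g-1}=m_1$. For $E\in K'$ the field $V=\sin t\,E$ lies in $\mathcal V$, so the quadratic form $E\mapsto I(V,V)$ is nonnegative on $K'$. Its trace on any $m_1$-dimensional subspace is at most $m_1\int_0^\pi(\cos^2t-\sin^2t)\,dt=0$. Hence it vanishes on $K'$, and \eqref{eq:pos} gives $I(V,Y)=0$ for all $Y\in\mathcal V$.

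Taking $Y$ supported between consecutive $t_i$, we find $V''+RV=0$, that is, $RE=E$. For general $Y$ we then get $\langle E(0),Y(0)\rangle=0$. Thus $K'\subset K$, and since $\dim K=m_1$, the two spaces are equal. Finally, let $\lambda\neq1$ be an eigenvalue of $R$. The trace of $R$ on the span of an eigenvector for $\lambda$ and of $m_1-1$ independent vectors of $K$ is $\lambda+m_1-1$. Hence $\lambda>1$.
\end{proof}

The following proposition is the main step toward rigidity. It is proved in Section~\ref{se:est}, using only what precedes it.

\begin{proposition}\label{pr:key}
If $\Ric_{m_1}\geq m_1$, then $\gamma_v|_{[0,\pi]}$ is alternating for every $v\in\nu^1A$.
\end{proposition}

\section{A sufficient condition to be isoparametric}\label{se:frames}

\begin{proposition}\label{pr:frames}
Suppose that $\Ric_{m_1}\geq m_1$ and that $\gamma_v|_{[0,\pi]}$ is alternating for every $v\in\nu^1A$. Then $N$ has constant curvature $1$. For $0<t<w$, the tube of radius $t$ about $A$ has $g$ distinct constant principal curvatures, and its focal set is $A\cup B$.
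\end{proposition}

\begin{proof}
The map $v\mapsto-\gamma_v'(w)$ from $\nu^1A$ to $\nu^1B$ is a continuous injection of closed connected $(n-1)$-manifolds, hence a bijection. So a geodesic normal to either of $A$, $B$ meets the other one normally after time $w$, in both directions. It follows that $\gamma_v$ is normal to $W_i$ at $t_i$ for every $i\in\Z$.

Along $\gamma_v$ let $K_i=\{E\in\mathcal E:E(t_i)\perp W_i\}$, a space of dimension $\mu_i$. Lemma~\ref{le:lin} shows that $R\geq1$ along all of $\gamma_v$. We may therefore apply that lemma to every segment $[t_i,t_i+\pi]$, with $A$ and $B$ interchanged if $i$ is odd. We find that $K_i\perp K_j$ for $0<j-i<g$, and that $R$ is the identity on $K_i$ over $[t_i,t_i+\pi]$. By \eqref{eq:adm}, any $g$ consecutive spaces $K_i$ span $\mathcal E$. Using $K_{i-g+1},\dots,K_i$ over $[t_i,t_{i+1}]$, we conclude that
\begin{equation}\label{eq:radial}
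RE=E\quad\text{for all }E\in\mathcal E\text{ and all }t .
\end{equation}
If $E\in K_i$, then rotating $\gamma_v$ about $\gamma_v(t_i)$ toward $E$ gives geodesics normal to $W_i$ at time $t_i$, and hence normal to $A$ at time $0$. So $\sin(t-t_i)E$ is an $A$-Jacobi field.

Define $\Psi:\nu^1A\times\R\to N$ by $\Psi(v,t)=\gamma_v(t)$. Over a small open set $U\subset\nu^1A$ choose a smooth orthonormal frame field $e_0=\gamma_v',e_1,\dots,e_{n-1}$ along $\Psi$, parallel in $t$, with $e_a\in K_{i(a)}$ and $0\leq i(a)<g$. The indices $a,b,c$ run from $1$ to $n-1$. Put
\[
s_a=\sin(t-t_{i(a)}),\qquad s_a'=\cos(t-t_{i(a)}).
\]
By the preceding paragraph there is a frame field $X_a$ on $U$, with dual coframe field $\eta^a$, such that $d\Psi(X_a)=s_ae_a$. Thus
\begin{equation}\label{eq:frame}
d\Psi=dt\,e_0+\sum_a s_a\eta^ae_a,\qquad \nabla e_0=\sum_a s'_a\eta^ae_a .
\end{equation}
The tube of radius $t$ therefore has principal curvatures $\cot(t_i-t)$, $0\leq i<g$, and its focal points are the points $\gamma_v(t_i)$.

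It remains to compute the curvature of $N$. The forms $\omega_{ab}=\langle\nabla e_a,e_b\rangle$ are smooth on all of $U\times\R$ and contain no $dt$. Write $[X_a,X_b]=\sum_c C^c_{ab}X_c$, where the coefficients are functions on $U$. Koszul's formula gives
\[
2s_as_b\,\omega_{ab}(X_c)=C^b_{ca}s_b^2-C^c_{ab}s_c^2+C^a_{bc}s_a^2 .
\]
At a fixed point of $U$ the right side is a quadratic form in $(\cos t,\sin t)$. It vanishes wherever $s_as_b$ does, to at least the same order, so it is a constant multiple of $s_as_b$. Hence $\omega_{ab}$ does not depend on $t$.

Let $D$ be the curvature tensor of $N$ minus the curvature tensor of constant curvature $1$, and let $D_{ab}=\langle D(d\Psi\,\cdot,d\Psi\,\cdot)e_a,e_b\rangle$. By \eqref{eq:frame} and the structure equations,
\[
D_{ab}=d\omega_{ab}-\sum_c\omega_{ac}\wedge\omega_{cb}+(s'_as'_b+s_as_b)\,\eta^a\wedge\eta^b .
\]
Since $s'_as'_b+s_as_b=\cos(t_{i(a)}-t_{i(b)})$, the form $D_{ab}$ contains no $dt$ and does not depend on $t$. But $d\Psi(X_c)=0$ at $t=t_{i(c)}$, so $D_{ab}(X_c,\cdot)=0$ there, and hence for all $t$. Thus $D_{ab}=0$. By \eqref{eq:radial} and the symmetries of a curvature tensor, $D=0$ at $\Psi(v,t)$ whenever $t\notin w\Z$. These points are dense in $N$, because $\Psi$ is onto.
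\end{proof}

\section{The comparison theorem}\label{se:main}

Granting Proposition~\ref{pr:key}, we can now prove our main result.

\begin{proof}[Proof of the Comparison Theorem]
Assume (b), and name the submanifolds so that $m=m_1$. By \eqref{eq:adm} we have $d_{g-1}<n-m$. Proposition~\ref{pr:minimax}, with $j=g-1$ and $p\in W_g$, gives $gw\leq\pi$. If equality holds, Propositions~\ref{pr:key} and~\ref{pr:frames} show that $N$ is covered by the unit sphere. The preimages of $A$ and $B$ form a dual pair, so they are connected. By Proposition~\ref{pr:frames} they are the focal submanifolds of an isoparametric family with $g$ principal curvatures.

Assume (a), and let $k$ be the least integer such that both $d_k$ and $d'_k$ are at least $n-1$. After interchanging $A$ and $B$ if necessary, $d_{k-1}<n-1$. Proposition~\ref{pr:minimax}, with $\ell=1$, $j=k-1$ and $p\in W_k$, gives
\begin{equation}\label{eq:k}
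d(A,B)\leq\pi/k .
\end{equation}
Now $k(m_1+m_2)=d_k+d'_k\geq2(n-1)$, so $k\geq g$. If $d(A,B)=\pi/g$, then $k=g$ and $d_g=d'_g=n-1$. The pair is then admissible, and we are in case (b).

Conversely, the focal submanifolds of an isoparametric family are at distance $\pi/g$ by \cite{Mu}.
\end{proof}

\begin{remark}\label{re:k}
The bound \eqref{eq:k} is attained by some pairs which are not admissible. In $\mathbf CP^r$ with $1\leq\sec\leq4$ and $r\geq3$, a point and the opposite hyperplane have $k=2$ and distance $\pi/2$. The complex quadric and $\R P^r$ have $k=4$ and distance $\pi/4$. We do not know whether equality in \eqref{eq:k} forces $N$ to be locally symmetric.
\end{remark}

An isoparametric family consists of the level sets of a homogeneous polynomial which satisfies the two differential equations of Cartan and M\"unzner. Given the topology, one inequality replaces all of these conditions.

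\begin{corollary}
Let $(A,B)$ be a dual pair in the round sphere, and let $f:S^n\to[-1,1]$ be a $C^1$ function with $f=1$ on $A$, $f=-1$ on $B$, and $|\nabla f|^2\leq g^2(1-f^2)$. Then $f$ is the restriction of a Cartan--M\"unzner polynomial of degree $g$.
\end{corollary}

\begin{proof}
The function $g^{-1}\arccos f$ is $1$-Lipschitz, so $d(A,B)\geq\pi/g$. Hence $A$ and $B$ are the focal submanifolds of an isoparametric family, and $d(\cdot,A)+d(\cdot,B)=\pi/g$. The Lipschitz bound now forces $f=\cos(g\,d(\cdot,A))$, which is the restriction of the polynomial of the family \cite{Mu}.
\end{proof}

\begin{remark}
In the round sphere a nearly extremal pair is nearly equidistant, with a constant independent of the dimension:
\[
0\leq d(p,A)+d(p,B)-w\leq2(\pi-gw)\qquad\text{for all }p\in S^n.
\]
To see this, we may assume $-p\notin A\cup B$. The half great circles from $-p$ to $p$ form an $(n-1)$-cycle, which is nonzero in $X_\infty$ and in $Y_\infty$ by the proof of Corollary~\ref{co:adm}. By Lemma~\ref{le:top}, one of them has $\beta\geq g$ and one has $\alpha\geq g$. Therefore
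\begin{align*}
d(-p,B)+(g-1)w+d(p,W_g)&\leq\pi,\\
d(-p,A)+(g-1)w+d(p,W_{g+1})&\leq\pi .
\end{align*}
Add these inequalities and use $d(-p,A)+d(-p,B)\geq w$.
\end{remark}

\section{Hypersurfaces with wide collars}\label{se:hyp}

Let $M\subset N$ be the common boundary of the disk bundles $N_1\supset A$ and $N_2\supset B$ of a dual pair of type $(m_1,m_2)$. For example, $M$ may be any hypersurface of $S^n$ isotopic to an isoparametric one. Let $r_i$ be the largest number such that every geodesic leaving $M$ normally into $N_i$ realizes the distance from $M$ up to time $r_i$. The normal exponential map embeds $M\times(-r_1,r_2)$, and $\min(r_1,r_2)$ is the normal injectivity radius of $M$. Put
\[
A^*=\{z\in N_1:d(z,M)\geq r_1\},\qquad B^*=\{z\in N_2:d(z,M)\geq r_2\}.
\]
We need the following fact about a cut locus at constant distance. Results of this kind go back to Omori \cite{Om}.

\begin{lemma}\label{le:smooth}
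If $d(z,M)\leq r_1$ for all $z\in N_1$, then $A^*$ is a smooth closed submanifold, and $N_1$ is the diffeomorphic image under $\exp$ of its normal disk bundle of radius $r_1$.
\end{lemma}

\begin{proof}
Follow the normal geodesics of $M$ into $N_1$ for time $r_1$, and reverse their velocities. This gives a closed connected embedded $(n-1)$-dimensional submanifold $\Lambda$ of the unit tangent bundle of $N$. The projection $\pr:\Lambda\to N$ has image $A^*$, so $A^*$ has empty interior. For $v\in\Lambda$ and $0\leq t\leq r_1$ we have $d(\gamma_v(t),A^*)=t$. The tangent space $T_v\Lambda$ is the space of $M$-Jacobi fields along $\gamma_v$, and no nonzero one vanishes at a point of $(0,r_1]$.

Let $\Lambda^\circ$ be the open set on which $d\pr$ has its maximal rank $a$. Let $v\in\Lambda^\circ$ and $q=\pr(v)$. A neighborhood of $v$ projects onto an $a$-dimensional submanifold $Q$, and by the Gauss lemma $\Lambda$ coincides with $\nu^1Q$ near $v$. We claim that they coincide near every point of $\nu^1_qQ$.

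Suppose first that $a\leq n-2$, and let $O$ be the open subset of the sphere $\nu_q^1Q$ near whose points they coincide. If $v'$ is in the closure of $O$, then $v'\in\Lambda$ and $T_{v'}\Lambda=T_{v'}\nu^1Q$, so $v'\in\Lambda^\circ$. Thus $\Lambda$ coincides near $v'$ with some $\nu^1Q'$. Projecting a neighborhood of a point of $O$ close to $v'$, we see that $Q'=Q$ near $q$. Hence $v'\in O$, and $O$ is the whole sphere.

Suppose next that $a=n-1$. Choose points $z_k\notin A^*$ tending to $q$ from the side of $Q$ opposite to $v$. Write $z_k=\gamma_{v_k}(s_k)$ with $v_k\in\Lambda$ and $s_k\to0^+$. A limit $v'$ of the $v_k$ is normal to $Q$ at $q$, because $\gamma_{v'}$ realizes the distance from $A^*$. It is not $v$, since the $z_k$ lie on the other side. So $-v\in\Lambda$. The same holds at nearby points of $Q$, and the claim is proved.

Applying the claim at $-v$, we see that for $v\in\Lambda^\circ$ no nonzero $M$-Jacobi field vanishes on $[-r_1,0)$. For $0<\epsilon<r_1$, the corresponding normal geodesic from $M$ of length $r_1+\epsilon$ therefore has index $n-1-a$. Let $v'$ be in the closure of $\Lambda^\circ$, and choose $\epsilon$ so that $\gamma_{v'}$ has no focal point of $M$ on $[-\epsilon,0)$. The index of a nondegenerate geodesic is locally constant, so $\gamma_{v'}(0)$ has focal multiplicity $n-1-a$, and $v'\in\Lambda^\circ$. Hence $\Lambda^\circ=\Lambda$. By the claim, $d(\cdot,A^*)=d(\cdot,Q)$ near $q$, so $A^*=Q$ near $q$. Thus $A^*$ is a submanifold and $\Lambda=\nu^1A^*$, from which the last assertion follows.
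\end{proof}

\begin{theorem}\label{th:hyp}
Suppose that $\sec\geq1$, or that the pair is admissible and $\Ric_\ell\geq\ell$ for $\ell=\min(m_1,m_2)$. Then $r_1+r_2\leq\pi/g$. Equality holds if and only if $N$ has constant curvature $1$ and $M$ is isoparametric.
\end{theorem}

\begin{proof}
We have $d(A^*,B^*)=r_1+r_2$. For each $\epsilon>0$, a diffeomorphism of $N$ which stretches the collar $M\times(-r_1,r_2)$ carries $A$ and $B$ into the $\epsilon$-neighborhoods of $A^*$ and $B^*$. The Comparison Theorem, applied to the image pairs, gives the inequality.

Suppose that $r_1+r_2=\pi/g$. If $\sec\geq1$, then \eqref{eq:k} for the image pairs gives $k=g$. So in both cases the pair is admissible and $\Ric_\ell\geq\ell$. Both $d_{g-1}$ and $d'_{g-1}$ are less than $n-\ell$. Apply \eqref{eq:minimax} with $j=g-1$ to the image pairs, in both orders, and let $\epsilon\to0$. We find that every point of $N$ is within $\pi/g$ of $A^*$ and of $B^*$. For $z\in N_1$ this gives $d(z,M)+r_2\leq d(z,B^*)\leq r_1+r_2$, and similarly for $N_2$. By Lemma~\ref{le:smooth}, $A^*$ and $B^*$ are submanifolds, and $M$ is a tube about each of them. The closed manifolds $A$ and $A^*$ are both deformation retracts of $N_1$, so they have the same dimension. The same holds for $B$ and $B^*$. Thus $(A^*,B^*)$ is a dual pair of type $(m_1,m_2)$ at distance $\pi/g$, and the Comparison Theorem applies. The converse follows from \cite{Mu}.
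\end{proof}

For minimal hypersurfaces this becomes a pointwise pinching theorem.

\begin{corollary}
Let $M_0$ be a minimal isoparametric hypersurface of $S^n$, and let $M$ be an embedded minimal hypersurface isotopic to $M_0$, with the corresponding unit normal. If all principal curvatures of $M$ lie between the smallest and the largest principal curvature of $M_0$, then $M$ is isoparametric.
\end{corollary}

\begin{proof}
In a compact connected manifold with positive Ricci curvature and minimal boundary, the least cut distance from the boundary equals the least focal distance \cite[Theorem~3]{Ho}. So each of $r_1$ and $r_2$ is at least as large for $M$ as for $M_0$, and $r_1+r_2\geq\pi/g$.
\end{proof}

\section{The estimate}\label{se:est}

It remains to prove Proposition~\ref{pr:key}. We use the strong maximum principle in the following form, where $\tr_\Pi$ denotes the trace of a quadratic form on a subspace $\Pi$.

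\begin{lemma}\label{le:max}
Let $f\geq0$ be a smooth function near a point $z_0$ of a Riemannian manifold, with $f(z_0)=0$, and let the kernel of $\Hess f$ at $z_0$ have dimension $m\geq1$. Suppose there is a constant $C$ such that at each point some $m$-dimensional tangent subspace $\Pi$ satisfies $\tr_\Pi\Hess f\leq C|\nabla f|$. Then the zero set of $f$ is an $m$-dimensional submanifold near $z_0$.
\end{lemma}

\begin{proof}
By the Morse lemma with parameters, there are coordinates $(y,x)$ centered at $z_0$, with $y\in\R^m$, in which $f=h(y)+|x|^2$. Here $h\geq0$, and $h$, $Dh$ and $D^2h$ vanish at $0$. Let $(\xi_i,\zeta_i)$, $1\leq i\leq m$, be the components of an orthonormal basis of $\Pi$ at the point $(y,0)$. The Riemannian and the coordinate Hessians differ there by $O(|Dh|)$, so
\[
\sum_iD^2h(\xi_i,\xi_i)+2\sum_i|\zeta_i|^2\leq C'|Dh| .
\]
It follows that $\zeta_i\to0$ as $y\to0$. The matrix $(a^{jk})=\sum_i\xi_i\otimes\xi_i$ is therefore bounded and uniformly positive definite near $0$, and $\sum a^{jk}h_{jk}\leq C'|Dh|$. Hopf's strong maximum principle, which requires no continuity of the coefficients \cite[Theorem~3.5]{GT}, gives $h=0$ near $0$.
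\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:key}]
Write $m=m_1$ and $d_*=d_{g-1}=n-1-m$. For $p\in W_g$ let $Z_p$ be the set of vectors $-\gamma'(\pi)$, where $\gamma$ is an alternating geodesic ending at $p$. This is a closed subset of the $m$-sphere $\nu^1_pW_g$. It is not empty, because equality holds in Proposition~\ref{pr:minimax} for $j=g-1$.

Define $\tau:\nu^1A\to N$ by $\tau(v)=\gamma_v(\pi)$, and compose $\tau$, where possible, with the projection of a tubular neighborhood of $W_g$ onto $W_g$. By Sard's theorem the regular values of this composition are dense in $W_g$. We shall show that $Z_p$ is open for each regular value $p$. Then $Z_p=\nu_p^1W_g$ for these $p$, and by taking limits for all $p\in W_g$. The map $-\gamma'(\pi)\mapsto\gamma'(0)$ is then a continuous injection of $\nu^1W_g$ into $\nu^1A$. Both are closed connected $(n-1)$-manifolds, so it is onto, which is the proposition.

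Fix a regular value $p$ and an alternating geodesic $\gamma$ ending at $p$.

\medskip\noindent\textit{Step 1. The geodesic $\gamma$ has index $d_*$ and nullity $m$.}
The rank of $d\tau$ at $\gamma'(0)$ is at least $\dim W_g=n-1-m$, so the nullity is at most $m$. The space $\mathcal V$ has codimension $d_*$ among the fields tangent to $A$ at $0$ and vanishing at $\pi$, so the index is at most $d_*$ by \eqref{eq:pos}. By Lemma~\ref{le:lin}, $I\leq0$ on the fields $\sin t\,E$, $E\in\mathcal E$. Hence the sum of index and nullity is at least $n-1=d_*+m$, and both bounds are attained.

Choose $\delta>0$ smaller than $w$ and than the injectivity radius of $N$, such that $\gamma$ has no focal point of $A$ on $[\pi-\delta,\pi)$. Put $L=\pi-\delta$ and $z_0=\gamma(L)$. Then $\gamma|_{[0,L]}$ is nondegenerate and has index $d_*$. Each $z$ near $z_0$ is the end point of a unique geodesic $\gamma^z$ normal to $A$ and close to $\gamma|_{[0,L]}$. This geodesic is also nondegenerate of index $d_*$. Its length $u(z)$ is a smooth function of $z$, whose gradient is its final velocity. Let $\rho=d(\cdot,p)$.

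\medskip\noindent\textit{Step 2. Near $z_0$ we have $u+\rho\geq\pi$. If equality holds at $z$, then $\gamma^z$ extends to an alternating geodesic ending at $p$.}
Let $\mathcal N$ be a $d_*$-dimensional space of smooth fields along $\gamma|_{[0,L]}$, tangent to $A$ at $0$ and vanishing at $L$, on which $I$ is negative definite. Choose a smooth family of paths $c_{z,V}:[0,L]\to N$ from $A$ to $z$, for $(z,V)$ near $(z_0,0)$ in $N\times\mathcal N$, such that $c_{z,0}$ is $\gamma^z$ with constant speed and $\frac{d}{ds}|_{s=0}\,c_{z_0,sV}=V$. For each $z$, the length of $c_{z,V}$ has a critical point at $V=0$. Its Hessian in $V$ is negative definite at $(z_0,0)$, and so also nearby. Hence, on a fixed neighborhood of $(z_0,0)$,
\begin{equation}\label{eq:shorter}
\operatorname{length}(c_{z,V})\leq u(z),\quad\text{with equality only if }V=0 .
\end{equation}
Extend the fields of $\mathcal N$ by zero to $[0,\pi]$. By \eqref{eq:pos}, $\mathcal N\cap\mathcal V=0$. So the linear map which sends $V\in\mathcal N$ to the components of the $V(t_i)$ normal to $W_i$, $0<i<g$, is injective, and by a count of dimensions it is bijective. The remaining normal directions are the $\gamma'(t_i)$. Therefore the map
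\[
(V,s_1,\dots,s_{g-1})\longmapsto\bigl(c_{z_0,V}(s_1),\dots,c_{z_0,V}(s_{g-1})\bigr)
\]
is transverse to $W_1\times\dots\times W_{g-1}$ at $(0,t_1,\dots,t_{g-1})$. By the implicit function theorem, for each $z$ near $z_0$ there is a small $V$ such that $c_{z,V}$ visits $W_1,\dots,W_{g-1}$ at times close to $t_1,\dots,t_{g-1}$.

Continue this path by the shortest segment from $z$ to $p$. The result visits $W_0,\dots,W_g$, so its length is at least $\pi$, and \eqref{eq:shorter} gives $u(z)+\rho(z)\geq\pi$. If equality holds, then $V=0$, and each of the $g$ pieces between visits is a shortest segment between $A$ and $B$. Since $z$ is an interior point of the last piece, there is no corner at $z$. This proves Step 2.

\medskip\noindent\textit{Step 3. At each point $z$ near $z_0$ of the hypersurface $H=\{u=L\}$ there is an $m$-dimensional subspace $\Pi\subset T_zH$ with}
\begin{equation}\label{eq:hessu}
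\tr_\Pi\Hess u\leq m\cot L .
\end{equation}
Along $\gamma^z$ choose a $d_*$-dimensional space $\mathcal N_z$ of fields vanishing at $L$ on which $I$ is negative definite. Since $n-1-d_*=m$, there are orthonormal $E_1,\dots,E_m\in\mathcal E$ such that each $V_i=\sin t\,E_i$ is $I$-orthogonal to $\mathcal N_z$. Write $V_i=J_i+U_i$, where $J_i$ is the $A$-Jacobi field with $J_i(L)=V_i(L)$. The field $J_i$ is $I$-orthogonal to all fields vanishing at $L$. So $U_i$ is $I$-orthogonal to $\mathcal N_z$, and $I(U_i,U_i)\geq0$ because the index is exactly $d_*$. Thus
\[
\sin^2L\,\Hess u(E_i,E_i)=\langle J_i'(L),J_i(L)\rangle=I(J_i,J_i)\leq I(V_i,V_i).
\]
Since $\Ric_m\geq m$, the sum of the right sides is at most
\[
m\int_0^L(\cos^2t-\sin^2t)\,dt=m\sin L\cos L .
\]
This proves \eqref{eq:hessu}, with $\Pi$ the span of the $E_i(L)$. The same computation along the shortest geodesic from $p$ to $z$, which has index $0$, gives
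\begin{equation}\label{eq:hessrho}
\tr_{\Pi'}\Hess\rho\leq m\cot\rho
\end{equation}
for every $m$-dimensional subspace $\Pi'$ orthogonal to $\nabla\rho$.

\medskip\noindent\textit{Step 4. The set $Z_p$ is open.}
Let $f=\rho|_H-\delta$. By Step 2, $f\geq0$, and $f(z_0)=0$. For $X$ tangent to $H$,
\begin{equation}\label{eq:hessf}
\Hess f(X,X)=\Hess\rho(X,X)-\langle\nabla\rho,\nabla u\rangle\Hess u(X,X).
\end{equation}
At $z_0$ we have $\nabla\rho=-\nabla u$, and near $z_0$ the angle between these two unit vectors is $\arcsin|\nabla f|$. A rotation through this angle carries the subspace $\Pi$ of Step 3 to a subspace $\Pi'$ orthogonal to $\nabla\rho$. The Hessians of $u$ and $\rho$ are bounded near $z_0$, so \eqref{eq:hessu}, \eqref{eq:hessrho} and \eqref{eq:hessf} give
\[
\tr_\Pi\Hess f\leq m(\cot\rho+\cot L)+C|\nabla f|\leq C|\nabla f| .
\]
The last inequality holds because $\rho\geq\delta$ on $H$ and $\cot L=-\cot\delta$.

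For $X\in T_{z_0}H$, let $J$ be the $A$-Jacobi field along $\gamma$ with $J(L)=X$, and let $\tilde J$ be the Jacobi field with $\tilde J(L)=X$ and $\tilde J(\pi)=0$. By \eqref{eq:hessf}, $\Hess f(X,\cdot)=\langle J'(L)-\tilde J'(L),\cdot\rangle$. So $X$ is in the kernel of $\Hess f$ exactly when $J(\pi)=0$. By Step 1 this kernel has dimension $m$.

Lemma~\ref{le:max} now shows that the zero set of $f$ is an $m$-dimensional manifold near $z_0$. By Step 2, the map $z\mapsto\delta^{-1}\exp_p^{-1}(z)$ sends it continuously and injectively into $Z_p$. Since $\nu_p^1W_g$ has dimension $m$, the image is a neighborhood of $-\gamma'(\pi)$ by invariance of domain. Thus $Z_p$ is open.
\end{proof}

This completes the proof of the Comparison Theorem.

\end{document}
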